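\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{{\bf On a comparison of Donaldson-Thomas invariants under relative Fourier-Mukai transforms}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\aA}{\mathcal{A}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a Calabi-Yau 3-fold with a K3, abelian or elliptic fibration, and let $Y$ be a Fourier-Mukai partner parameterizing stable sheaves on the fibers. We prove that the stable pair invariants of $X$ and $Y$ determine each other by finite wall-crossing formulas. Hence their Gromov-Witten invariants determine each other, in all genera and all curve classes. No condition is imposed on the singular fibers.
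\end{abstract}

\section{Introduction}
In this article we compare the curve counting invariants of derived equivalent Calabi-Yau 3-folds. Curves are counted by Donaldson-Thomas (DT) invariants of rank one, or equivalently by the stable pair invariants $P_{n,\beta}$ of~\cite{PT}. A Fourier-Mukai transform changes the rank, so any comparison has to pass through sheaves of higher rank. This was Toda's motivation for computing the rank two D0-D6 invariants in~\cite{To10}.

The wall-crossing formula of Joyce-Song~\cite{JS} and Kontsevich-Soibelman~\cite{KS} suggests how to proceed, but there are two difficulties. First, the two large volume limits have to be joined by a path of stability conditions. This is not automatic, as stability manifolds can be disconnected~\cite{Nor}, \cite{OY}. Second, the path involves complexes of all ranks, and their invariants have to be converted back into curve counts. We settle both points for transforms along a fibration.

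\subsection{Relative Fourier-Mukai transforms}
A Calabi-Yau 3-fold is a smooth complex projective 3-fold $X$ with $K_X\cong\oO_X$ and $H^1(\oO_X)=0$.

\begin{defi}\label{def:rel}
An equivalence $\Phi\colon D^b(Y)\to D^b(X)$ is a \emph{relative Fourier-Mukai transform} if it satisfies the following.
\begin{itemize}
\item The objects $\Phi(\oO_y)$ are Gieseker stable sheaves for some ample divisor.
\item There are line bundles $L_X$, $L_Y$ with $\Phi(-\otimes L_Y)\cong\Phi(-)\otimes L_X$, such that $L_Y$ is globally generated and not numerically trivial.
\end{itemize}
\end{defi}
The main examples are due to Bridgeland-Maciocia~\cite{BM}. There $X\to S$ is a K3, abelian or elliptic fibration, $Y\to S$ is a three dimensional fine moduli space of stable sheaves on its fibers, and $L_X$, $L_Y$ come from $S$. Such $X$ and $Y$ need not be birational, and may even have different fundamental groups~\cite{Sch}.

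\subsection{Comparison of curve counting invariants}
The following is our main result.
\begin{thm}\label{thm:main}
Let $\Phi\colon D^b(Y)\to D^b(X)$ be a relative Fourier-Mukai transform of Calabi-Yau 3-folds. Then finitely many applications of the wall-crossing formula express each $P_{n,\beta}(Y)$ as a polynomial in the $P_{n',\beta'}(X)$, and each $P_{n,\beta}(X)$ as a polynomial in the $P_{n',\beta'}(Y)$.
\end{thm}
The operations which produce these polynomials are listed in Section~\ref{sec:rules}. Their coefficients are built from the Euler form, the Joyce-Song coefficients, the topological Euler characteristics and the orders of the torsion groups of $H^2$. By Pardon's proof~\cite{Par} of the MNOP conjecture, the Gromov-Witten invariants of $X$ and $Y$ then determine each other.

We do not treat every derived equivalence. In particular the Pfaffian-Grassmannian pair mentioned in~\cite{To10} has no fibration, and our method does not apply to it.

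\subsection{Stability conditions}
Let $\Stab^{\dag}(X)$ be the component of the space of stability conditions which contains the large volume limit~\cite{Li26}, \cite{LLL}, \cite{Che}. Theorem~\ref{thm:main} rests on the following two statements.
\begin{thm}\label{thm:link}
A relative Fourier-Mukai transform takes $\Stab^{\dag}(Y)$ onto $\Stab^{\dag}(X)$.
\end{thm}
\begin{thm}\label{thm:rank}
On any Calabi-Yau 3-fold $X$, the wall-crossing formula expresses the DT-invariants for $\sigma\in\Stab^{\dag}(X)$ as polynomials in the stable pair invariants, and conversely.
\end{thm}
Earlier comparisons concern flops~\cite{To13}, \cite{Cal}, an autoequivalence of Weierstrass fibrations~\cite{OS}, and abelian 3-folds~\cite{OPT}. Our proof of Theorem~\ref{thm:link} borrows two ideas from Li~\cite{Li25}: restricting a stability condition to a divisor, and building one from two hearts. For ample $L$ and Li's stability conditions, the double tilt description given by Lemma~\ref{lem:small} is due to Cheng-Feyzbakhsh~\cite{CF}. For sheaves and tilt-semistable objects, Theorem~\ref{thm:rank} is due to Feyzbakhsh-Thomas~\cite{FT0}, \cite{FT1}, assuming the Bayer-Macr\`i-Toda conjecture. Section~\ref{sec:rank} follows their strategy, with estimates adapted to the corrected inequality which is now known.

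\subsection{Notation and convention}
All classes are taken modulo numerical equivalence. We fix a norm $\|\cdot\|$ on the numerical Grothendieck group, and stability conditions satisfy the support property for it. For $\sigma=(Z,\pP)$ we write $Z=R+iB$ and $\aA=\pP(0,1]$. The mass is $m(E)$, and $d(\sigma,\tau)$ is the distance between slicings. Harder-Narasimhan is abbreviated to HN. The letter $C$ denotes positive constants which do not depend on the object under consideration.

\section{Stability conditions on 3-folds}
In this section and the next, $Y$ is a Calabi-Yau 3-fold. We fix a globally generated line bundle $L$ on $Y$ which is not numerically trivial.

\subsection{Deformations}
We use the following standard facts~\cite{Br07}, \cite{Br08}, \cite{Bay}. If $|Z'-Z|\le\epsilon|Z|$ on semistable objects for a small $\epsilon$, then the segment from $Z$ to $Z'$ lifts to a path which stays within distance $\epsilon$ of $\sigma$. Two stability conditions with the same central charge and distance less than one are equal. A deformation which fixes $B$ fixes $\aA$. Stability of a set of objects of one class is an open condition.

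We call a real functional $W$ \emph{free} for $\sigma$ if $W(E)\le C|B(E)|$ for all semistable $E$ of phase in $[1/2,3/2]$. By the support property, it is enough to check this for phases near $1$.

\begin{lem}\label{lem:free}
If $W$ is free, then $(Z+KW,\aA)$ for $K\ge0$ is a path of stability conditions.
\end{lem}
\begin{proof}
It suffices to bound the constant in the support property while $K$ stays bounded. Put $Z^K=Z+KW$, with real part $R^K$, and let $E\in\aA$ be $Z^K$-semistable. Take the exact sequence $0\to E'\to E\to E''\to0$ with $E'\in\pP(1/2,1]$ and $E''\in\pP(0,1/2]$. Freeness gives
$$R^K(E')\le-|R(E')|+KC\,B(E),\quad R^K(E'')\ge|R(E'')|-KC\,B(E).$$
Semistability excludes $R^K(E')<0<R^K(E'')$. It follows that $R^K(E')\ge-|Z^K(E)|$ and $R^K(E'')\le|Z^K(E)|$. Hence
$$m(E)\le|R(E')|+|R(E'')|+B(E)\le(3+2KC)|Z^K(E)|.$$
Since $\|E\|\le Cm(E)$, this is the required bound.
\end{proof}

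\subsection{Geometric stability conditions}
We call $\sigma$ \emph{geometric} if every $\oO_y$ is stable of phase $1$ and $Z(\oO_y)=-1$. Then
$$B=\omega\ch_2+\gamma\ch_1+c_0\rk$$
for a real divisor class $\omega$, a real curve class $\gamma$ and a real number $c_0$.

On a variety of dimension $n$, a stable object of $\aA$ other than $\oO_y$ is a complex of vector bundles in degrees $[1-n,0]$, and in degrees $[1-n,-1]$ if its phase is $1$. This follows by taking Hom to and from the $\oO_y$, as in~\cite[Lemma~10.1]{Br08}. Thus a stable subobject in $\pP(1)$ of a sheaf is some $\oO_y$, so the sheaves in $\pP(1)$ are zero-dimensional. It also follows that the structure sheaf of a curve in $Y$ has no map from $\pP(>1)$ or to $\pP(\le0)$. So it lies in $\aA$, and $\omega$ is nef. The same holds after any small change of $\omega$, hence $\omega$ is ample.

We call $\sigma$ \emph{$L$-small} if $d(\sigma,\sigma\otimes L)<1$. This condition is open, and invariant under $\widetilde{\mathrm{GL}}{}^+_2(\mathbb{R})$. For geometric $\sigma$ we put
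$$a(E)=\tfrac12\bigl(B(E\otimes L)-B(E\otimes L^{-1})\bigr),\quad \lambda=L^2\omega\ge0,\quad \mu=a/\rk.$$
Up to a constant, $\mu$ is the slope for the movable class $L\omega$. For a sheaf, $\mu^-$ is the least slope of a torsion free quotient. For a torsion free sheaf, $\mu^+$ is the greatest slope of a subsheaf.

\begin{lem}\label{lem:small}
Let $\sigma$ be geometric and $L$-small.

(i) We have $\pP(\ge\phi)\otimes L\subset\pP(\ge\phi)$ and $m(E\otimes L^{\pm1})\le Cm(E)$.

(ii) The functionals $a\pm\frac{\lambda}{2}\rk$ are free, and hence so is $a$.

(iii) If $E\in\pP(>0)$, then $E\in D^{\le0}$ and $\mu^-(\hH^0(E))\ge\lambda/2$. If $E\in\pP(\le0)$, then $E\in D^{\ge-1}$ and $\hH^{-1}(E)$ is torsion free with $\mu^+\le-\lambda/2$.

(iv) There is $\kappa>0$ such that, for $0<\theta\le1/4$, we have $\mu^-(\hH^0(E))\ge\kappa\theta$ if $E\in\pP(\ge\theta)$, and $\mu^+(\hH^{-1}(E))\le-\kappa\theta$ if $E\in\pP(\le-\theta)$.
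\end{lem}
\begin{proof}
(i) Put $d_0=d(\sigma,\sigma\otimes L)$ and let $E\in\pP(\phi)$. By the Koszul complex of four general sections, $E\otimes L$ is an iterated extension of copies of $E\otimes L^{-j}[j]$ for $0\le j\le3$. These lie in $\pP(\ge\phi)$. Hence $E\otimes L\in\pP[\phi,\phi+d_0]$, and $E\otimes L^{-1}\in\pP[\phi-d_0,\phi]$ by adjunction. As $d_0<1$, their masses are at most $C\|E\|\le Cm(E)$. The general case follows because the mass is subadditive in triangles~\cite{Ike}.

(ii) Let $D\in|L|$ be smooth. By (i), the cones $E|_D$ and $(E\otimes L)|_D$ lie in $\pP[\phi,\phi+1]$ and have mass at most $Cm(E)$. The values of $B$ on them are $a(E)\mp\frac\lambda2\rk E$. For $\phi\in[1/2,3/2]$ these values are at most $C|\sin\pi\phi|m(E)$.

(iii) Only the bounds on the slopes remain to be shown. Since $\pP(\phi)\otimes\oO_D\subset\pP(\ge\phi)$, there is a stability condition on $D$ for which the pushforward preserves HN filtrations~\cite[Corollary~2.2.2]{Pol}. It is geometric, so its heart is the tilt of $\Coh(D)$ at a torsion pair $(\mathcal T,\mathcal F)$. We have $B\ge0$ on $\mathcal T$ and $B\le0$ on $\mathcal F$.

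If $E\in\pP(>0)$, then $\hH^0(E)|_D=\hH^0(E|_D)\in\mathcal T$. So every torsion free quotient $Q$ of $\hH^0(E)$ has $B(Q|_D)\ge0$. If $E\in\pP(\le0)$, then $\hH^{-1}((E\otimes L)|_D)\in\mathcal F$. For $G\subset\hH^{-1}(E)$ and general $D$, this sheaf contains $(G\otimes L)|_D$. So $B((G\otimes L)|_D)\le0$.

(iv) Apply (iii) after replacing $B$ by $B\pm\delta\omega^2\ch_1$, where $\delta$ is a small constant times $\theta$. This moves phases by less than $\theta$, and changes $\mu$ by $\pm\delta L\omega^2$.
\end{proof}

We call such a $\sigma$ \emph{generic} if $B$ vanishes only on multiples of the class of a point, and no class of non-zero rank has slope $0$ or $\pm\lambda/2$. This excludes countably many hyperplanes. Let $\bB$ be the tilt of $\Coh(Y)$ at $\mu=0$, so that $a\ge0$ on $\bB$. For generic $\sigma$, Lemma~\ref{lem:small}~(iii) gives
\begin{align}\label{tilt}
\aA\subset\langle\bB[1],\bB\rangle,\quad \bB\subset\pP(-1,1].
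\end{align}
Thus $(\bB\cap\aA,\bB\cap\aA[-1])$ is a torsion pair on $\bB$.

For generic $\sigma$, every object of $\pP(1)$ is a zero-dimensional sheaf. Indeed let $E\in\pP(1)$ be stable, so its class is a multiple of that of a point. Its quotient $\hH^0_{\bB}(E)$ lies in $\pP(1)$, hence has $a=0$ by freeness. Then $\hH^{-1}_{\bB}(E)$ also has $a=0$, and all the cohomology sheaves of $E$ are torsion. A non-zero two term complex of vector bundles with torsion cohomology has $\ch_1\ne0$. So $E$ is some $\oO_y$.

Put $\mathbb D=\mathbf{R}\hH om(-,\oO_Y)[1]$. The \emph{dual} of $\sigma$ has slicing $\mathbb D\pP(-\phi)$ and central charge $\overline{Z\circ\mathbb D}$. Duality preserves the properties of being geometric, $L$-small and generic, and it replaces $a$ by $a\circ\mathbb D$.

\subsection{The distinguished component}
We quote the following results. By~\cite[Theorem~E]{Che}, the component $\Stab^{\dag}(Y)$ does not depend on a polarization.
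\begin{thm}\label{thm:known}
(i) \emph{\cite{Li26}, \cite{LLL}, \cite{CF}.} Let $Y\subset\mathbb P^N$ have hyperplane class $H$. For $\mathrm{Im}\,z\gg0$ there is a continuous family of geometric $\sigma_z\in\Stab^{\dag}(Y)$ with central charge $-\int e^{-zH}\ch\cdot\td(Y)/\td(\mathbb P^N)$. The distance $d(\sigma_z,\sigma_z\otimes\oO(H))$ tends to zero as $\mathrm{Im}\,z\to\infty$.

(ii) \emph{\cite[Theorem~1.1]{Xu}.} For each class $v$ there are $z$ with arbitrarily large imaginary part such that all $H$-Gieseker stable sheaves of class $v$ are stable objects in the heart of $\sigma_z$.

(iii) \emph{\cite[Section~4]{Che}.} Let very ample $L_1,L_2$ embed $Y$ into $\mathbb P=\mathbb P^{N_1}\times\mathbb P^{N_2}$, and put $\tau=\td(Y)/\td(\mathbb P)$. Let $\omega$ be a positive rational combination of $L_1,L_2$. For $t\gg0$ there are geometric $\sigma_t\in\Stab^{\dag}(Y)$ with $Z_t=-\int e^{-it\omega}\ch\cdot\tau$, such that $d(\sigma_t,\sigma_t\otimes L_j)\to0$ as $t\to\infty$. Their semistable objects satisfy
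\begin{align}\label{scaled}
\Bigl|\int L_1^jL_2^k\ch(E)\tau\Bigr|\le Ct^{-j-k}|Z_t(E)|,
\end{align}
with $C$ independent of $t$.
\end{thm}
In (i) and (iii), the distance from $\sigma$ to $\sigma\otimes M$ tends to zero for every line bundle $M$. Indeed $M^{\pm1}$ is a direct summand of a long truncation of a left resolution by sums of powers of $\oO(H)$, or of $L_1$. So tensoring by $M^{\pm1}$ lowers phases by an amount tending to zero. Moreover (\ref{scaled}) shows that $\sigma_t\otimes L_1$ is a small deformation of $\sigma_t$. Hence $\Stab^{\dag}(Y)$ is preserved by tensoring with line bundles.

\begin{lem}\label{lem:partner}
Let $\sigma_1$ be geometric and $L$-small. After a small deformation of $\sigma_1$ and a twist by a line bundle, there is a geometric and $L$-small $\sigma_2\in\Stab^{\dag}(Y)$ with
\begin{align}\label{pair}
Z_2=Z_1+W-iw\rk,\quad W=\gamma'\ch_1+c'\rk,
\end{align}
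where $W$ is real, $\gamma'L>0$ and $w>0$.
\end{lem}
\begin{proof}
Let $\beta+i\omega$ be the coefficient of $\ch_2$ in $Z_1$. By the hard Lefschetz theorem, $\gamma=-\omega\xi$ for a real divisor class $\xi$. A general line in $N^1(Y)_{\mathbb R}$ is dense modulo the lattice. So after a small deformation, $\beta$ and $\omega$ are rational and $\xi-b\omega$ is integral for some real $b$. After a twist we have $\xi=b\omega$.

Choose very ample $L_1,L_2$ proportional to $k\omega\pm\beta$ for $k\gg0$. Writing subscripts for the graded pieces, put
$$Z'=-\int e^{-(b+it)\omega-\tau_1}\ch\cdot\tau+(\beta-b\omega)(\ch\cdot\tau)_2.$$
The classes $\tau_1,\beta,\omega$ lie in the span of $L_1,L_2$. By (\ref{scaled}) we have $|Z'-Z_t|\le C|Z_t|/t$ on semistable objects. So $Z'$ is the charge of an $L$-small deformation of $\sigma_t$ for $t\gg0$.

The integrals in (\ref{scaled}) lie in a fixed lattice. Hence along the deformation they vanish for $j+k>0$ on semistable objects of mass at most one, and such an object $E$ has the integer charge $-\chi(E)$. It follows that the $\oO_y$ stay stable.

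Let $\sigma_2$ be obtained by dividing the imaginary part of $Z'$ by $t$. Expanding the exponential gives (\ref{pair}), with $\gamma'=t^2\omega^2/2+O(1)$ and $w=t^2\omega^3/6+O(1)$.
\end{proof}

\section{Comparison of large volume limits}
In this section we prove the following proposition, and deduce Theorem~\ref{thm:link}.
\begin{prop}\label{prop:link}
Two geometric and $L$-small stability conditions $\sigma_1,\sigma_2$ satisfying (\ref{pair}) lie in the same connected component.
\end{prop}
For a small real functional $U$ vanishing on points, let $\sigma_j^U$ be the deformation with charge $Z_j+iU$. The pair $(\sigma_1^U,\sigma_2^U)$ satisfies the same hypotheses, and so does the dual pair. We may therefore assume that both $\sigma_j$ are generic. They have the same $a$, $\lambda$ and $\bB$. The constants in the next three lemmas depend only on (\ref{pair}), on the support constants, on $d(\sigma_j,\sigma_j\otimes L)$, and on the size of neighborhoods in which the hypotheses persist. So they can be chosen uniformly for all small generic $U$.

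\subsection{Estimates of masses}
\begin{lem}\label{lem:top}
If $F\in\pP_1(\le-1/4)$, then its $\sigma_2$-HN factors of phase greater than $1/2$ have total mass at most $C\rk\hH^{-1}(F)$. If $T\in\pP_1(\ge1/4)$, then its $\sigma_2$-HN factors of phase less than $-1/2$ have total mass at most $C\rk\hH^0(T)$.
\end{lem}
\begin{proof}
The two statements are dual, and we prove the first. For $k\ge0$ put $F_k=F\otimes L^{-k}$, which lies in $\pP_1(\le-1/4)$. Let $S_k\to F_k$ be its truncation in $\pP_2(>0)$.

Let $S$ be either $S_k$ or $S_{k+1}\otimes L$, and let $S'$ be the cone of $S\to F_k$. Then $S\in\pP_2(>0)$. By Lemma~\ref{lem:small}~(iii), $S'\in D^{\ge-1}$ and $\hH^{-1}(S')$ is torsion free with $\mu^+\le\lambda/2$. By the same statement for $\sigma_1$ and genericity, $S'[-1]\in\pP_1(\le0)$. Thus $S\in\pP_1(\le0)$, and (\ref{tilt}) gives $S\in\bB\cap\aA_2\cap\aA_1[-1]$. Also $\hH^{-1}(S)\subset\hH^{-1}(F_k)$. With $\rho=\rk\hH^{-1}(S)$ we obtain
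\begin{align}\label{BS}
0\le B_2(S)=B_1(S)-w\rk S\le w\rho\le w\rk\hH^{-1}(F).
\end{align}

We claim that $S=S_{k+1}\otimes L$ vanishes once $k$ exceeds a constant. By Lemma~\ref{lem:small}~(iv), the slopes of $\hH^{-1}(S)$ are at most $-\kappa/4-k\lambda$. If $\lambda>0$, we have
$$w\rho\ge B_2(S)-B_2(S_{k+1})=a(S)-\tfrac\lambda2\rk S\ge k\lambda\rho.$$
If $\lambda=0$, tensoring by $L$ does not change slopes. So the argument above also gives $S\otimes L^k\in\aA_1[-1]$, whence $B_1(S)\le-ka(S)$. Then
$$0\le B_2(S)\le(w-k\kappa/4)\rho.$$
In either case $\rho=0$ for large $k$. By (\ref{BS}), $S$ is then a sheaf in $\pP_2(1)$. So it is zero-dimensional and lies in $\pP_1(1)$, which forces $S=0$.

Put $d_0=d(\sigma_2,\sigma_2\otimes L)$, and let $t_k$ be the $\sigma_2$-mass of $F_k$ in phases above $(1+d_0)/2$. Let $V$ be the truncation of $F_{k+1}$ in phases above $(1-d_0)/2$. Then $F_k$ and $V\otimes L$ have the same HN factors above $(1+d_0)/2$. Hence
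$$t_k\le Cm_2(V)\le C\bigl(t_{k+1}+B_2(S_{k+1})\bigr).$$
The claim and (\ref{BS}) give $t_0\le C\rk\hH^{-1}(F)$. The remaining factors of phase above $1/2$ have mass at most $CB_2(S_0)$.
\end{proof}

\begin{lem}\label{lem:key}
There is $K>0$ such that $R_1(F)+Ka(F)\ge m_1(F)/2$ for all $F$ in $\pP_2(\ge0)\cap\pP_1(\le0)$, and for all $F$ in $\pP_2(\le0)\cap\pP_1(\ge0)$.
\end{lem}
\begin{proof}
By duality it is enough to treat the first intersection. Objects of $\pP_2(0)$ are zero-dimensional sheaves shifted by $[-1]$, and satisfy the inequality. After removing such a factor we may assume $F\in\pP_2(>0)$. Then $F\in\bB\cap\aA_2\cap\aA_1[-1]$.

For $0<\theta\le1/4$, take the exact sequence $0\to F'\to F\to F''\to0$ in $\aA_1[-1]$ with $F'\in\pP_1(-\theta,0]$ and $F''\in\pP_1(-1,-\theta]$. Put $h(\theta)=|B_1(F')|$. Taking cohomology with respect to $\bB$, we find that $F''\in\bB$, and we obtain an exact sequence in $\bB$,
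$$0\to I\to F''\to T\to0.$$
Here $I$ is a quotient of $F$ in $\bB$, so $I\in\aA_2$ and $a(I)\le a(F)$. The object $T[-1]$ is a quotient of $F'$ in $\aA_1[-1]$, so $T\in\pP_1(1-\theta,1]$ and $0\le B_1(T)\le h(\theta)$. By Lemma~\ref{lem:small}~(ii) we have $a(T)\le Ch(\theta)$. Lemma~\ref{lem:small}~(iv) now gives
\begin{align}\label{ranks}
\rk\hH^0(T)\le Ch(\theta),\quad \rk\hH^{-1}(F'')\le\frac C\theta\bigl(a(F)+h(\theta)\bigr).
\end{align}
Since $B_1(F'')=B_2(I)+B_1(T)-w\rk T+w\rk F''$, it follows that
$$|B_1(F)|\le\frac C\theta\bigl(a(F)+h(\theta)\bigr).$$
We integrate this against $d\theta/\theta$ over $[\theta_0,1/4]$. An HN factor of phase $-\phi$ and mass $M$ contributes at most $\pi\phi M$ to $h(\theta)$, and only for $\theta>\phi$. So $\int h(\theta)\theta^{-2}d\theta\le\pi m_1(F)$, and
\begin{align}\label{log}
|B_1(F)|\log\frac1{4\theta_0}\le C\Bigl(\frac{a(F)}{\theta_0}+m_1(F)\Bigr).
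\end{align}

Now take $\theta=1/4$ and put $s=a(F)+|B_1(F)|$. The objects $F''$ and $T$ have the same $\sigma_2$-HN factors of non-positive phase. So Lemma~\ref{lem:top} and (\ref{ranks}) give $R_2(F'')\ge-Cs$.

Fix a small $\delta>0$. Passing to $\sigma_1^{\delta W}$ increases $\mu$, because $\gamma'L>0$. By Lemma~\ref{lem:small}~(iii), the object $F''\in\bB$ has no map to $\pP_1^{\delta W}(\le-1)$. Thus $F''\in\pP_1^{\delta W}(-1,0]$, and $B_1(F'')+\delta W(F'')\le0$. Therefore $R_1(F'')=R_2(F'')-W(F'')\ge-Cs$.

On $\pP_1(-1,-1/4]$ we have $m_1\le-R_1+3|B_1|$. Hence $m_1(F'')\le Cs$, and $R_1(F)\ge m_1(F)/\sqrt2-Cs$. The lemma follows from (\ref{log}) with $\theta_0$ small.
\end{proof}

\subsection{Construction of a path}
Let $\sigma_3=(Z_1+Ka,\aA_1)$. It is joined to $\sigma_1$ by Lemma~\ref{lem:free}.
\begin{lem}\label{lem:order}
We have $\pP_2(\ge0)\subset\pP_3(>-2/5)$ and $\pP_2(\le0)\subset\pP_3(<2/5)$.
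\end{lem}
\begin{proof}
By duality we only prove the first inclusion, which is clear on $\pP_2(0)$. Suppose that an object of $\pP_2(>0)$ has a non-zero map to $G\in\pP_3(\le-2/5)$. The map factors through $\hH^0_{\bB}(G)$, a subobject in $\aA_1[-1]$ of the truncation of $G$ in phases above $-1$. So we may assume $G\in\bB\cap\aA_1[-1]$.

In $\bB$, let $I\ne0$ be the largest subobject of $G$ lying in $\aA_2$. Let $T$ be the largest subobject of $G/I$ lying in $\aA_1$, and let $G'\subset G$ be its preimage. Then $G/G'\in\aA_1[-1]$, so $G'$ is also a subobject of $G$ in $\aA_1[-1]$. Lemma~\ref{lem:key} applies to $I$ and to $T$, and gives
$$R_3(G')\ge\tfrac12\bigl(m_1(I)+m_1(T)\bigr)\ge\tfrac12|B_1(G')|.$$
So the phase of $Z_3(G')$ is at least $-\pi^{-1}\arctan2>-2/5$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:link}]
The number $K$ is uniform in $U$, and $\sigma_3$ varies continuously with $U$. So for all small generic $U$ we have
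\begin{align}\label{order}
\pP_2^U(\ge0)\subset\pP_3(>-9/20),\quad \pP_2^U(\le0)\subset\pP_3(<9/20).
\end{align}
We deform both $\sigma_3$ and $\sigma_2$ to the central charge $R_3+iB_2$.

Put $\cC=\pP_3(-1/2,1/2]$. By (\ref{order}), $B_2+U\ge0$ on $\pP_3[9/20,11/20]$. Take for $U$ a small positive multiple of $B_2-B_1=-w\rk$. Then $B_2-\epsilon B_1\ge0$ on this category, for some $\epsilon>0$. We apply Lemma~\ref{lem:free} to $\sigma_3$ rotated by a right angle, and add $\epsilon^{-1}(B_2-\epsilon B_1)$ to $B_1$. After rescaling the imaginary part, we reach $\sigma_4$ with
$$Z_4=R_3+iB_2,\quad \pP_4(-1/2,1/2]=\cC.$$

Next we claim that, for some $\epsilon>0$ and all $\sigma_2$-semistable $E$ of phase in $[1/2,3/2]$,
\begin{align}\label{R3}
R_3(E)\le-\epsilon m_2(E)+C|B_2(E)|.
\end{align}
By duality we may assume that the phase is at most $1$. Take $U=\delta W$ with $\delta>0$ small and generic, and put $\eta=d(\sigma_2,\sigma_2^U)$. Consider the triangle $E_+\to E\to E_-$ with $E_+\in\pP_2^U(>1)$ and $E_-\in\pP_2^U(0,1]$. It shows that $E_+\in\aA_2$ and $E_-\in\pP_2[1/2,1+\eta]$. By (\ref{order}), $E_+\in\pP_3(11/20,29/20)$, so $R_3(E_+)\le-\|E_+\|/C$.

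We have $B_2(E_-)\le B_2(E)$ and $B_2(E_-)+\delta W(E_-)\ge0$. Hence $-W(E_-)\le B_2(E)/\delta$. The sum of $|B_2|$ over the HN factors of $E_-$ is at most $B_2(E)+2\pi\eta m_2(E_-)$. Since $R_3=R_2-W+Ka$ and $a$ is free, we get
$$R_3(E_-)\le-m_2(E_-)+(1+KC)\bigl(B_2(E)+2\pi\eta m_2(E_-)\bigr)+B_2(E)/\delta.$$
For small $\delta$ this proves (\ref{R3}). So $R_3-\epsilon R_2$ is free for $\sigma_2$. By Lemma~\ref{lem:free} and a rescaling, $\sigma_2$ is joined to $\sigma_5=(R_3+iB_2,\aA_2)$.

It remains to see that $\sigma_4=\sigma_5$. By (\ref{order}), a $\sigma_5$-semistable $E\in\aA_2$ has a subobject $E'\in\cC[1]$ with quotient $E''\in\cC$. We have $R_3(E')\le0\le R_3(E'')$. If the phase of $E$ exceeds $1/2$, then $E''=0$. Otherwise $R_3(E')=0$, so $E'\in\pP_4(3/2)$, and $B_2(E')\ge0$ forces $E'=0$. Thus $\pP_5(-1/2,1/2]\subset\cC$. These two hearts are therefore equal, and so are $\sigma_4$ and $\sigma_5$.
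\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:link}]
By Theorem~\ref{thm:known}~(ii), there is $\sigma\in\Stab^{\dag}(X)$ with $d(\sigma,\sigma\otimes L_X)<1$, for which all $\Phi(\oO_y)$ are stable of the same phase. Up to the action of $\mathbb C$, the stability condition $\Phi^{-1}\sigma$ is geometric and $L_Y$-small. It lies in $\Stab^{\dag}(Y)$ by Lemma~\ref{lem:partner} and Proposition~\ref{prop:link}.
\end{proof}

\section{Donaldson-Thomas invariants}
In this section we relate the invariants for $\Stab^{\dag}(X)$ to those for tilt stability. We fix a Calabi-Yau 3-fold $X$ and a very ample divisor $H$.

\subsection{Tilt stability}
We recall some facts from~\cite{BMS}, \cite{FT0}. For a class $v$, put
$$(r,c,d,e)=\Bigl(\rk,\frac{H^2\ch_1}{H^3},\frac{H\ch_2}{H^3},\frac{\ch_3}{H^3}\Bigr),\quad a_b=c-br,\quad\Delta=c^2-2rd.$$
Let $\bB_b$ be the tilt of $\Coh(X)$ at $c/r=b$. For $w>b^2/2$, tilt stability is defined by the slope $\nu_{b,w}=(d-wr)/a_b$ on $\bB_b$. Semistable objects satisfy
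$$\Delta\ge0,\quad H(\ch_1^2-2r\ch_2)+Ca_b^2\ge0.$$
So for fixed $(b,w)$ and bounded slope, the Hodge index theorem bounds $|r|$, $|d|$ and $\|\ch_1\|$ by $Ca_b$.

Let $\ell$ be a line meeting the parabola $w=b^2/2$ at $b=x$ and $b=y$, with $x<y$. We call $y-x$ its \emph{width}. We say that $v$ \emph{lies on} $\ell$ if
$$(r,c,d)=p\,(1,y,y^2/2)-q\,(1,x,x^2/2)$$
with $p,q\ge0$, not both zero. Then $a_x=p(y-x)$, $a_y=q(y-x)$ and $\Delta=a_xa_y$. The class of a semistable object with $a_b>0$ lies on the line through $(b,w)$ of slope $\nu_{b,w}$, and the object is semistable along this line. For fixed $v$ the intervals $[x,y]$ are nested. \emph{Raising} the line enlarges the interval, and does not increase $p$ or $q$. Above a given line there are finitely many walls, contained in a finite set depending only on $(r,c,d)$.

We use the corrected Bayer-Macr\`i-Toda inequality in the following weak form.
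\begin{thm}\label{thm:BMT}\emph{\cite{LLPZ}, see also \cite{Rek}, \cite{OAI}.}
There is $C$ such that every object which is semistable on a line of width at least $C$ satisfies
\begin{align}\label{BMT}
e\le(py^3-qx^3)/6+C(p+q)(y-x).
\end{align}
\end{thm}
For $b=(x+y)/2$ and $\alpha=(y-x)/2$, this is the inequality $\ch_3^b\le(\alpha^2/6+2C)H^2\ch_1^b$. Applying it on one line above all the walls, we obtain the following.
\begin{itemize}
\item[$(\ast)$] For fixed $(r,c,d)$, the number $e$ is bounded above on objects which are semistable on a sufficiently wide line. After twisting, the same holds for $e-d^2/2c$ when $r=0$ and $c$ is bounded.
\end{itemize}

\subsection{Wall-crossing formula}\label{sec:rules}
For $\sigma\in\Stab^{\dag}(X)$, the stacks of semistable objects of fixed class and phase are of finite type~\cite{LLL}. The same holds for tilt-semistable objects with $a_b>0$, see~\cite{BLM}. The Behrend function identities for complexes are proved in~\cite{To20}. So the construction of~\cite{JS} gives invariants $\DT_\sigma(v)$ and $J_{b,w}(v)$, as in~\cite{PiT}, \cite{FT0}. We write $J_\infty(v)$ for the value above all the walls.

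We say that a stability condition \emph{refines} another one in class $v$ if the semistable objects of class $v$ for the latter are exactly the objects whose HN factors for the former have equal slope for the latter. A small perturbation is a refinement. Our invariants obey the following rules.
\begin{itemize}
\item[(R1)] If $J$ denotes the invariants for a stability condition and $J'$ those for a refinement, then
$$J(v)=J'(v)+\sum_{l\ge2}\ \sum_{v_1+\cdots+v_l=v}u(v_1,\dots,v_l)J'(v_1)\cdots J'(v_l).$$
The sum is finite, the $v_j$ have the slope of $v$, and $u$ is the Joyce-Song coefficient. Comparing the two sides of a wall gives a formula of the same shape. In it, a decomposition $v=v_1+v_2$ whose slopes cross has total coefficient $\pm\chi(v_1,v_2)$.
\item[(R2)] An invariant is zero if there is no semistable object.
\item[(R3)] The invariants are preserved by derived equivalences and by duality.
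\item[(R4)] Let $t_X$ be the order of the torsion of $H^2(X,\mathbb Z)$. Above all the walls, the semistable objects of rank $1$ are twisted ideal sheaves, and those of rank $-1$ are twisted duals of stable pairs~\cite{FT1}. So $J_\infty$ is $t_X$ times a rank one DT-invariant or a stable pair invariant. The former are polynomials in the latter, and so are the invariants $N_{n,\beta}$ counting sheaves of dimension at most one~\cite{Br11}, \cite{To12}.
\end{itemize}
For the last point, recall that $N_{n,0}=-\chi(X)\sum_{k|n}k^{-2}$. For $\beta\ne0$ the number $N_{n,\beta}$ is periodic in $n$, and $(-1)^{n-1}nN_{n,\beta}$ is a coefficient of the logarithm of the stable pair series when $n\gg0$.

\begin{defi}
Regard the invariants as indeterminates, subject to (R1)--(R4) and $P_{0,0}=1$. An invariant is \emph{determined} if it lies in the $\mathbb Q$-subalgebra generated by the $P_{n,\beta}(X)$.
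\end{defi}
Theorems~\ref{thm:main} and~\ref{thm:rank} are meant in this formal sense. By (R1), the invariants at one point of $\Stab^{\dag}(X)$ are polynomials in those at any other point.

\subsection{Comparison with tilt stability}
Let $\sigma$ be $\sigma_z$ or its dual, where $z\in\mathbb Q(i)$ and $\mathrm{Im}\,z\gg0$. After rescaling, $B=d-sc+ur$ for rational $s,u$. Let $b$ be rational with $|b-s|<1/2$, and put $w=sb-u$. Then $w-b^2/2$ is large, and $B=(d-wr)-sa_b$. By Lemma~\ref{lem:small} for $L=\oO(H)$, the heart $\aA$ is a tilt of $\bB_b$ and $a_b$ is free. Let $\sigma^K=(Z+Ka_b,\aA)$.

Fix $B_0>0$. We choose $b$ with such a large denominator that every object of $\bB_b$ with $a_b=0$ and $B\le B_0$ is a sheaf of dimension at most one. This is possible because a slope semistable sheaf $G$ of slope $b$ has $B(G[1])\ge(w-b^2/2)\rk G$.

\begin{lem}\label{lem:limit}
Suppose $0<B(v)\le B_0$ and $a_b(v)\ge0$. Then the path $\sigma^K$ meets finitely many walls for $v$. For $K\gg0$, it refines $\nu_{b,w}$-stability in class $v$ if $a_b(v)>0$, and it gives slope stability of one-dimensional sheaves if $a_b(v)=0$.
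\end{lem}
\begin{proof}
The positive values of $a_b$ are bounded away from zero. So tilt-semistable objects with $a_b>0$ and $|B|\le B_0$ have bounded slope. By (\ref{BMT}) and the bounds on $r,d,\ch_1$, they satisfy
\begin{align}\label{Rbound}
R\ge-Ca_b.
\end{align}
Put $f=(R+Ka_b)/B$, a decreasing function of the phase. We have $f(v)\ge-M$ for some $M>0$ independent of $K$.

Let $E\in\aA$ be $\sigma^K$-semistable with $0<B(E)\le B_0$ and $f(E)\ge-M$. Its subobjects have $R+Ka_b\ge-MB_0$. The HN factors of $F=\hH^{-1}_{\bB_b}(E)$ satisfy (\ref{Rbound}), so $R+Ka_b\le-(K-C)a_b(F)$ on the subobject $F[1]$. Hence $E\in\bB_b$ for $K\gg0$. Applying the same lower bound to its HN factor with $a_b=0$, and (\ref{Rbound}) to the others, we get $R(E)\ge-MB_0-Ca_b(E)$.

This applies to every summand of a decomposition of $v$ on a wall with $K\gg0$. So the values of $(a_b,B,R)$ on the summands lie in a finite set, and there are finitely many walls.

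Suppose $a_b(v)>0$, and let $E$ be $\sigma^K$-semistable of class $v$. If it is not tilt-semistable, its first HN factor $E'$ is a subobject in $\aA$ with $a_b(E')/B(E')<a_b(v)/B(v)$. By (\ref{Rbound}) for the factors of $E/E'$, the number $R(E')$ is bounded above. So $f(E')<f(v)$ for $K\gg0$, a contradiction.

Conversely let $E$ be tilt-semistable of class $v$. Let $E''$ be its last $\sigma^K$-HN factor, with kernel $E'$. We have seen that $E''\in\bB_b$, so $0\to E'\to E\to E''\to0$ is exact in $\bB_b$. By (\ref{Rbound}) for the factors of $E'$, the number $R(E'')$ is bounded above. For $K\gg0$, the inequality $f(E'')\ge f(v)$ then forces $E''$ to have the tilt slope of $E$. We conclude by induction on $B(v)$.

If $a_b(v)=0$, the semistable objects and the above exact sequences consist of one-dimensional sheaves. This gives the last assertion.
\end{proof}

\begin{prop}\label{prop:tilt}
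The stable pair invariants are polynomials in the $\DT_\sigma(v)$. If all the $J_{b,w}(v)$ are determined, then so are all the $\DT_\sigma(v)$.
\end{prop}
\begin{proof}
Let $v$ have rank $-1$. Taking first $s$ and then $\mathrm{Im}\,z$ large, we have $a_b(v)>0$, $B(v)>0$ and $J_{b,w}(v)=J_\infty(v)$. So the first assertion follows from Lemma~\ref{lem:limit}, (R1) and (R4).

For the second, we show that $\DT_{\sigma^K}(v)$ is determined for all $K\ge0$ and $0<B(v)\le B_0$. We use induction on $B(v)$, for $\sigma$ and its dual together. The functor $\mathbb D[1]$ preserves $B$ and changes the sign of $a_b$, when $b$ is replaced by $-b$. So we may assume $a_b(v)\ge0$. Every non-trivial decomposition in (R1) involves smaller positive values of $B$. Hence the claim follows from Lemma~\ref{lem:limit}.

If $B(v)=0$, we use (R1) to pass to a nearby general $z$. There every class which occurs has $B\ne0$ or $r=c=d=0$. In the latter case, freeness of $a_b$ shows that both $\bB_b$-cohomology objects of a semistable object of phase $1$ have $a_b=B=0$. So it is a zero-dimensional sheaf, and (R4) applies.
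\end{proof}

\section{Reduction to rank one}\label{sec:rank}
In this section we prove the following.
\begin{prop}\label{prop:FT}
All the invariants $J_{b,w}(v)$ are determined.
\end{prop}
It is enough to treat $J_\infty$. Indeed we may raise the line, apply (R1) at each wall, and use induction on $a_b(v)$ for a fixed rational $b\in(x,y)$.

Suppose that some $J_\infty(v_0)$ is not determined, and let $(r_0,c_0,d_0,e_0)$ be the coordinates of $v_0$. We choose $v_0$ with $|r_0|$ minimal, and with $c_0$ minimal if $r_0=0$. By $(\ast)$ we may then take $e_0$ maximal for the given $(r_0,c_0,d_0)$. By (R4) we have $|r_0|\ne1$. The numerical statements below are symmetric under $(r,c,d,e)\mapsto(-r,c,-d,e)$ and $b\mapsto-b$. So we write the argument for $r_0\ge0$.

We call a class on a line \emph{safe} if
$$\begin{cases}p<r_0,\ q<2, & \text{when } r_0\ge2,\\ p<1,\ q<2,\ a_x<c_0, & \text{when } r_0=0.\end{cases}$$
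This condition is open. It is preserved by raising the line and by passing to summands on a wall. By the choice of $v_0$, the invariant $J_\infty$ of a safe class is determined. So the same induction shows that the invariants of safe classes are determined.

For $n\gg0$ put $v=v_0-\ch(\oO_X(-n))$. Let $\ell_s$ be the line on which $v$ lies with $x=-n+s$. Both $v_0$ and $\oO_X(-n)[1]$ lie on $\ell_0$. The implied constants below do not depend on $n$.

\begin{lem}\label{lem:strip}
If $0\le s\le1$ and some object of class $v$ is semistable on $\ell_s$, then $s=O(1/n)$.
\end{lem}
\begin{proof}
Suppose $r_0\ge2$. On $\ell_0$ we have $y=O(1)$ and $q(v_0)=O(n^{-2})$. So $e-(py^3-qx^3)/6$ is $O(n)$ for $v_0$, and therefore also for $v$.

Let $\mu_v=c(v)/r(v)$ and $D=\Delta(v)/r(v)^2$. Then $(\mu_v-x)(\mu_v-y)=D$. Up to a term independent of $s$, we have
$$(py^3-qx^3)/6=r(v)D\,(2\mu_v-x-y)/6.$$
For $0\le s\le1$ we have $\mu_v-x=nr_0/(r_0-1)+O(1)$ and $\mu_v-y=n/(r_0-1)+O(1)$. So the derivative of the displayed function in $s$ is at most $-n^2/C$. Now (\ref{BMT}) gives $sn^2=O(n)$.

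Suppose $r_0=0$, and twist everything by $\oO_X(n)$. Then
$$x=s,\quad y=\frac{2c_0n}{c_0+s}+O(1),\quad d(v)=c_0n+O(1),\quad e(v)=\frac{c_0n^2}2+O(n).$$
Start with a semistable object, and lower the line until its right end is $3y/4$. Whenever we meet a wall, we replace the object by its stable factor of rank $-1$, and continue with the lines of that factor.

As long as the width is at least $y/2$, we have $\Delta=O(n)$, hence $a_x=O(1)$ and $p<1$. So there is exactly one factor of rank $-1$, and the others have rank zero and $c=O(1)$. Each factor of rank zero lowers $\Delta$ by at least $n/C$, so there are $O(1)$ of them in total. The left end therefore stays bounded, and the width stays above $y/2$.

A factor of rank zero has $0<d/c\le y/2+O(1)$. By $(\ast)$ it satisfies $e\le dy/4+O(n)$. By (\ref{BMT}), the final object of rank $-1$ satisfies $e\le\frac d3\cdot\frac{3y}4+O(n)$. Adding these inequalities, we obtain
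$$\frac{c_0n^2}2\le\frac{c_0^2n^2}{2(c_0+s)}+O(n).$$
Hence $s=O(1/n)$.
\end{proof}

\begin{lem}\label{lem:unsafe}
Suppose that $v$ is a sum of at least two classes of semistable objects on $\ell_s$ with $s\le1$, and that one summand $v_1$ is not safe. Then $s=0$, there are two summands, and $v_1=v_0+j[\oO_P]$ for a point $P$ and some $j\ge0$.
\end{lem}
\begin{proof}
If $r_0\ge2$, then $p(v)=r(v)/(1-D(\mu_v-x)^{-2})$ increases with $s$. It equals $r_0+O(n^{-2})$ at $s=0$, and its derivative for $|s|\le1$ is comparable to $1/n$. If $r_0=0$, then $p(v)=O(1/n)$ and $a_x(v)=c_0+s$. In both cases $q(v)<2$.

As $v_1$ is not safe, we have $p(v_1)\ge r_0$ in the first case and $a_x(v_1)\ge c_0$ in the second. Together with Lemma~\ref{lem:strip}, this gives $|s|=O(1/n)$, and $a_x=O(1/n)$ for every other summand. Such a summand has rank $0$ or $-1$. Rank zero is impossible, since $a_x=c$ would be a positive element of a fixed lattice. As $q(v)<2$, there is exactly one other summand $v_2$. It has rank $-1$, $c=n$ and $\Delta=O(1)$.

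So $v_2\otimes\oO_X(n)$ has coordinates $(-1,0,k,e')$ with $0\le k=O(1)$, and $v_1$ has coordinates
$$(r_0,\ c_0,\ d_0-k,\ e_0+nk-e').$$
By $(\ast)$, both $e'$ and $e_0+nk-e'$ are bounded above. Hence $k=0$ for $n\gg0$, and $s=0$. By (R4) and the Hodge index theorem, $v_2$ is the class of $\oO_X(-n)[1]$. In the symmetric case $r_0<0$, it is the class of the ideal sheaf of $j\ge0$ points twisted by $\oO_X(n)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:FT}]
By Lemma~\ref{lem:strip}, the invariant of $v$ vanishes on $\ell_1$. We raise the line through the finitely many walls above $\ell_1$. By Lemma~\ref{lem:unsafe}, (R4) and the maximality of $e_0$, every term of (R1) is determined, apart from the one with $v_1=v_0$. For $n\gg0$ the line $\ell_0$ lies above all the walls for $v_0$. Hence
$$J_\infty(v)=\pm t_X\,\chi(\oO_X(-n),v_0)\,J_\infty(v_0)+(\text{determined terms}).$$
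The left hand side is determined, because $v$ has rank $r_0-1$. The coefficient is non-zero for $n\gg0$. So $J_\infty(v_0)$ is determined, which contradicts its choice.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:rank} and~\ref{thm:main}]
Theorem~\ref{thm:rank} follows from Propositions~\ref{prop:tilt} and~\ref{prop:FT}. Applied to $Y$, it writes $P_{n,\beta}(Y)$ as a polynomial in invariants $\DT_\sigma(v)$ with $\sigma\in\Stab^{\dag}(Y)$. We have $\DT_\sigma(v)=\DT_{\Phi\sigma}(\Phi v)$ by (R3), and $\Phi\sigma\in\Stab^{\dag}(X)$ by Theorem~\ref{thm:link}. Applied to $X$, Theorem~\ref{thm:rank} writes these invariants as polynomials in the $P_{n',\beta'}(X)$. The same argument with $\Phi^{-1}$ gives the other direction.
\end{proof}

\end{document}
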